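\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,booktabs,enumitem}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Linearized Boltzmann--Nordheim equation from many-body dynamics]{Derivation of the linearized Boltzmann--Nordheim equation for all kinetic times from many-body quantum dynamics}
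\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the linearized Boltzmann--Nordheim equation from the Hamiltonian dynamics of a lattice Bose gas in the thermodynamic limit. The gas is in its Gibbs state at infinite temperature and fixed density. The on-site interaction has small strength $g$ and either sign, and no particle-number cutoff is imposed. We treat a Wick-ordered three-body interaction in every dimension, including the attractive chain, and a two-body interaction in dimensions $d\ge3$ with second-neighbour hopping. The result holds up to time $s_0g^{-2}$ for every $s_0$. It is uniform in the classical-field limit, and therefore also gives the linearized wave kinetic equation for discrete quintic and cubic Schr\"odinger equations. The proof uses no expansion in Feynman diagrams. It rests on a Kato smoothing estimate for the interacting dynamics and on an approximate solution whose growth is controlled by a pure birth process.
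\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Bose gas with highly occupied modes is expected to behave like a random classical field. The field evolves by the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\ii\partial_tu=-\Delta u\pm|u|^{2p-2}u,
\end{equation}
and its law is a Gibbs measure built from the conserved energy and mass. The equilibrium part of this picture has been justified in many settings \cite{LNR15,LNR21,NZZ25}. For the focusing quintic equation in one dimension, L\"u, Nam and Zhu \cite{LNZ26} derived the Gibbs measure from a gas with an attractive three-body interaction, up to the optimal mass of \cite{OST22}. Time-dependent correlations were derived in \cite{FKSS19,RS25,NZZ26}. These results concern a fixed volume and, where time enters, a fixed time interval. They do not describe how the gas \emph{relaxes}. In a large system with weak coupling $g$, relaxation should occur at times of order $g^{-2}$ and follow the quantum Boltzmann equation of Nordheim \cite{Nor28}.

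Our goal is to prove this prediction for fluctuations around a Gibbs state. On a box $\Lambda\subset\Z^d$ we consider the Hamiltonian and the state
\[
\mathbb H_\Lambda=\sum_{x,y\in\Lambda}h(x-y)a_x^*a_y+\frac{\kappa g}{p\,\sigma^{p-1}}\sum_{x\in\Lambda}{:}a_x^{*p}a_x^p{:}\,,
\qquad \Gamma_\tau=\frac{e^{-\cN/\tau}}{\operatorname{Tr}e^{-\cN/\tau}} .
\]
Here $h$ is a hopping matrix with dispersion relation $\omega$, $\kappa=\pm1$, and $\cN$ is the particle number. The colons denote Wick ordering in $\Gamma_\tau$, and $\sigma^2$ is the variance of the occupation of one site. With this scaling, the limit $\tau\to\infty$ is the lattice version of \eqref{nls} with Gaussian data.

The choice $d=1$, $p=3$, $\kappa=-1$ is a lattice counterpart of the Hamiltonian in \cite{LNZ26}. For an attractive interaction, $e^{-\beta\mathbb H_\Lambda-\cN/\tau}$ has infinite trace for every $\beta>0$, which is why a cutoff is needed there. The state $\Gamma_\tau$ is the Gibbs state with $\beta=0$. It is invariant for both signs of the coupling and has an infinite-volume limit without any cutoff.

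Let $\Xi(f)$ be the fluctuation of the Wigner function on the spatial scale $g^{-2}$, tested against $f(r,k)$, and let $\alpha_t$ be the Heisenberg evolution. Our first result, Theorem~\ref{thm:B}, states that for every $s\geq0$,
\begin{equation}\label{informal}
\operatorname{Tr}\big[\alpha_{s/g^2}(\Xi(f'))^*\,\Xi(f)\,\Gamma_\tau\big]\longrightarrow\la f',f_s\ra,
\qquad
\partial_sf_s+\nabla\omega\cdot\nabla_rf_s=-\cC f_s,\quad f_0=f,
\end{equation}
when first $\Lambda\uparrow\Z^d$ and then $g\to0$. The operator $\cC$ is the linearized Boltzmann--Nordheim collision operator. Our second result, Theorem~\ref{thm:F}, shows that the correlations of the field itself decay exponentially, at the rate given by Fermi's golden rule.

The weak-coupling limit of a many-body quantum system has been studied conditionally or term by term in \cite{Hug83,ESY04,BCEP08,LS09}. Collision terms near a condensate were obtained in \cite{CH23}. For the classical cubic equation in $d\ge3$ with regular random data, Deng and Hani derived the nonlinear wave kinetic equation \cite{DH23a,DH23b}. In one dimension, \cite{VW24} reaches times shorter than the kinetic time. For hard spheres at equilibrium, the linearized Boltzmann equation was derived for all times in \cite{BGSS23}.

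The closest earlier work is that of Lukkarinen and Spohn \cite{LS11}. They proved golden-rule decay for the defocusing cubic lattice NLS in its Gibbs measure at positive temperature. We also recall an announcement by Madsen, Nam, Spohn and Tran of an analogue for lattice fermions, which we have not been able to consult. The theorem of \cite{LS11} has three restrictions:
\begin{enumerate}[label=(\roman*)]
\item the kinetic time $s$ must be small;
\item it concerns the field correlation, which sees only the loss term of the collision operator, so the Boltzmann equation itself is not obtained;
\item the system is classical, and for the lattice Laplacian the dimension is at least four.
\end{enumerate}
We remove all three at infinite temperature. To our knowledge, \eqref{informal} is the first derivation of a linearized quantum Boltzmann equation from a translation-invariant Hamiltonian at arbitrary kinetic times. We do not treat positive $\beta$, the continuum, or the nonlinear kinetic equation.

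\section{Problem formulation and main results}

\subsection{Classical and quantum models}

\subsubsection*{The general setup}
Let $\T^d=(\R/2\pi\Z)^d$ carry its Haar probability measure $\mathrm dk$. The hopping matrix $h$ is the convolution with symbol
\[
\omega(k)=\sum_{j=1}^d\epsilon(k^j),\qquad \epsilon(k)=-2\cos k-2\zeta\cos2k .
\]

\begin{assumption}\label{ass}
One of the following holds:
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $p=3$, $d\ge1$ and $\zeta=0$;
\item $p=2$, $d\ge3$ and $\zeta\in\R\setminus\{0,\pm\frac14\}$.
\end{enumerate}
\end{assumption}

\subsubsection*{Conventions}
We fix $s_0\geq1$ and $\tau_0>0$, take $g>0$ small, and put
\[
T=s_0g^{-2},\qquad \ell=\log(1/g),\qquad \nu=2p-1 .
\]
Constants, including those implied by $\lesssim$, may depend on $d,\zeta,s_0,\tau_0$. Inner products are antilinear in the first argument, and $\la t\ra=1+|t|$. The boxes $\Lambda$ are cubes centred at the origin.

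\subsubsection*{The quantum model}
Let $\tau\in[\tau_0,\infty)$, $\rho=(e^{1/\tau}-1)^{-1}$ and $\sigma=\sqrt{\rho(1+\rho)}$. The operators $\mathbb H_\Lambda$ and $\Gamma_\tau$ act on the bosonic Fock space over $\ell^2(\Lambda)$, with
\[
{:}a^{*2}a^2{:}=a^{*2}a^2-4\rho\,a^*a+2\rho^2,\qquad
{:}a^{*3}a^3{:}=a^{*3}a^3-9\rho\,a^{*2}a^2+18\rho^2a^*a-6\rho^3 .
\]
We write
\[
\phi_x=\sigma^{-1/2}a_x,\qquad \la A\ra=\operatorname{Tr}[A\Gamma_\tau],\qquad \alpha_t(A)=e^{\ii t\mathbb H_\Lambda}Ae^{-\ii t\mathbb H_\Lambda}.
\]

\subsubsection*{The classical model}
The value $\tau=\infty$ denotes the following system. The $\phi_x$ are independent standard complex Gaussian variables, $\phi_x^*=\overline{\phi_x}$, and $\la\cdot\ra$ is the expectation. The map $\alpha_t$ is composition with the flow of
\begin{equation}\label{dnls}
\ii\partial_t\phi_x=\sum_{y\in\Lambda}h(x-y)\phi_y+\kappa g\,{:}|\phi_x|^{2p-2}\phi_x{:}\,,
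\end{equation}
where ${:}|\phi|^2\phi{:}=(|\phi|^2-2)\phi$ and ${:}|\phi|^4\phi{:}=(|\phi|^4-6|\phi|^2+6)\phi$. This flow preserves Lebesgue measure and $\sum_x|\phi_x|^2$. It is therefore global and preserves the Gaussian measure.

\subsubsection*{The kinetic model}
Let $\mathrm d\mathbf k$ be the Haar probability measure on the set of $(k_1,\dots,k_p,k_1',\dots,k_p')\in(\T^d)^{2p}$ with $\sum k_j=\sum k_j'$. Put
\[
D\varphi=\sum_j\varphi(k_j)-\sum_j\varphi(k'_j),\qquad \Omega=D\omega .
\]
We define the collision operator $\cC$ on $L^2(\T^d)$ and the self-energy $\Sigma$ by
\begin{align}
\la\varphi',\cC\varphi\ra&=\pi(p-1)!^2\int\delta(\Omega)\,\overline{D\varphi'}\,D\varphi\dd\mathbf k,\label{defC}\\
\Sigma(k)&=p!\,(p-1)!\int_0^\infty\mathrm dv\int_{k_p'=k}e^{-\ii v\Omega}\dd\mathbf k .\label{defS}
\end{align}
Here $\delta(\Omega)$ means $\frac1{2\pi}\int_\R e^{-\ii v\Omega}\dd v$, with the $v$-integral taken last. Both $v$-integrals converge absolutely, and $\cC$ and $\Sigma$ are bounded, by \eqref{Mdecay} and Section~\ref{sec:end}. Inserting a factor $e^{-\eta|v|}$ and letting $\eta\downarrow0$ shows that $\cC\ge0$ and $\operatorname{Re}\Sigma\ge0$.

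The operator $-\cC$ is the linearization at $n\equiv\rho$ of the Boltzmann--Nordheim operator
\[
n\longmapsto\frac{2\pi\,p!\,(p-1)!}{\sigma^{2p-2}}\int_{k_1=k}\delta(\Omega)\Big[\prod_j(1+n(k_j))n(k'_j)-\prod_jn(k_j)(1+n(k_j'))\Big]\dd\mathbf k .
\]
It is also the linearization at $n\equiv1$ of the wave kinetic operator of \eqref{dnls}.

\subsection{Main results}
For a Schwartz function $f$ on $\R^d\times\T^d$, define the fluctuation field
\[
\Xi(f)=\sum_{x,y\in\Lambda}J_f(x,y)\big(\phi_x^*\phi_y-\la\phi_x^*\phi_y\ra\big),\qquad
J_f(x,y)=g^d\int f(g^2x,k)e^{\ii k\cdot(x-y)}\dd k .
\]

\begin{theorem}[\textbf{Derivation of the linearized Boltzmann--Nordheim equation}]\label{thm:B}
Let Assumption~\ref{ass} hold, and let $\kappa=\pm1$. Let $f,f'$ be Schwartz functions, and let $f_s\in L^2(\R^d\times\T^d)$ solve
\[
\partial_sf_s+\nabla\omega(k)\cdot\nabla_rf_s=-\cC f_s,\qquad f_0=f .
\]
Then, for every $s_0\geq1$,
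\[
\lim_{g\to0}\ \sup_{\tau_0\le\tau\le\infty}\ \sup_{0\le s\le s_0}\ \limsup_{\Lambda\uparrow\Z^d}\
\Big|\big\la\alpha_{s/g^2}(\Xi(f'))^*\,\Xi(f)\big\ra-\la f',f_s\ra\Big|=0 .
\]
\end{theorem}

Thus the time-reversible dynamics produces an irreversible equation, with both gain and loss terms, on any kinetic time interval. The next theorem concerns the field $\phi^*(f)=\sum_{x\in\Lambda}f(x)\phi_x^*$, where $f\in\ell^2(\Z^d)$.

\begin{theorem}[\textbf{Golden-rule decay of the field correlation}]\label{thm:F}
Let Assumption~\ref{ass} hold, and let $\kappa=\pm1$ and $K>0$. For all small $g$, all $\tau\in[\tau_0,\infty]$, all $0\le t\le s_0g^{-2}$ and all unit vectors $f,f'\in\ell^2(\Z^d)$,
\[
\limsup_{\Lambda\uparrow\Z^d}\Big|\big\la\alpha_t(\phi^*(f'))^*\phi^*(f)\big\ra
-e^{1/(2\tau)}\int\overline{\hat f'(k)}\,\hat f(k)\,e^{-\ii t\omega(k)-g^2t\Sigma(k)}\dd k\Big|\le C_K\ell^{-K}.
\]
\end{theorem}

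\begin{remark}
The decay rate $\operatorname{Re}\Sigma(k)=\pi p!(p-1)!\int_{k'_p=k}\delta(\Omega)\dd\mathbf k$ is positive for every $k$. Indeed, a configuration with $k_j=k_j'$ for all $j$ and $\nabla\omega(k_{p-1})\neq\nabla\omega(k)$ is a regular point of $\{\Omega=0\}$.
\end{remark}

\begin{remark}
In case \textup{(B)}, Wick ordering only shifts the chemical potential. In case \textup{(A)}, it also adds a two-body counterterm, which cancels the effective pair interaction created by the background density. Our proof needs this cancellation. In case \textup{(B)} the value $\zeta=0$ is excluded because the two-particle band is then flat at total momentum $(\pi,\dots,\pi)$.
\end{remark}

\subsection{Outline of the proof and difficulties}
Since the state is Gaussian and invariant, observables form a Fock space on which the dynamics has a symmetric generator. We call the quanta of this space \emph{particles}; they carry a sign and count the factors $\phi^*$ and $\phi$ in an observable. The interaction turns $j$ particles at one site into $\nu+1-j$ particles. In particular, one particle branches into $\nu$ at a rate of order $g^2$. The difficulty is to control later encounters of these particles over a time in which the particle number grows exponentially.

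The first ingredient is a smoothing estimate for the \emph{interacting} dynamics (Proposition~\ref{prop:smooth}). It says that the total time during which $\nu$ particles occupy one site is at most a power of $\ell$. On time intervals slightly shorter than $g^{-2}$, this quantity in one sector is bounded by a constant plus half its value in the neighbouring sectors. After $O(\ell)$ iterations the trivial bound suffices. Conservation of the norm then allows us to add up the intervals.

The second ingredient is an approximate solution in which particles branch and are damped, but never merge. We show that merging reproduces the damping up to a small error. Consequently, the norm lost by one generation is gained by the next, as in a pure birth process with linear rates. Such a process does not explode, and this is why $s_0$ may be arbitrary. Because the smoothing estimate loses only a power of $\ell$, we can stop after $\ell^{1/4}$ generations. Crude combinatorial bounds are then enough.

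Several tools are borrowed. The Fock representation is that of Araki and Woods \cite{AW63}. Smooth operators were introduced by Kato \cite{Kat66}, and applied to weakly coupled systems with a fixed number of particles in \cite{IO72}. Generators are studied sector by sector in \cite{LQSY04,GP20}. The use of unitarity or invariance to stop an expansion goes back to \cite{EY00,LS11,BGSS23}.

\subsubsection*{Organization of the paper}
Section~\ref{sec:fock} reduces the problem to Proposition~\ref{prop:main}. Section~\ref{sec:smooth} proves the smoothing estimate, and Section~\ref{sec:branch} constructs the approximate solution. Section~\ref{sec:end} concludes. Appendix~\ref{app} contains the dispersive bounds for the free kernel
\[
G_t(x)=\int e^{\ii k\cdot x-\ii t\omega(k)}\dd k .
\]

\section{From the many-body dynamics to a hierarchy in Fock space}\label{sec:fock}

\subsection{The generator}
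Let $\cF=\bigoplus_n\cF_n$ be the symmetric Fock space over $\ell^2(\Z^d\times\{+,-\})$, with annihilation operators $b_{x\pm}$ and vacuum $|0\ra$. With $\vartheta=e^{1/(4\tau)}$, we represent the field by
\[
\phi_x=\vartheta\,b_{x+}+\vartheta^{-1}b_{x-}^*,
\]
and we write $\hat A=A|0\ra$ for a polynomial $A$ in $\phi,\phi^*$. Put $[n]=\sinh(n/2\tau)/\sinh(1/2\tau)$, with $[n]=n$ for $\tau=\infty$. Define
\begin{align}
\cL&=\cL_0+g\cA,\qquad \cL_0=\sum_{x,y}h(x-y)\big(b_{x+}^*b_{y+}-b_{x-}^*b_{y-}\big),\notag\\
\cA&=\frac\kappa p\sum_x\sum_{\mu,\mu'=0}^p\binom p\mu\binom p{\mu'}[\mu+\mu'-p]\;b_{x+}^{*\mu}\,b_{x-}^{*(p-\mu')}\,b_{x+}^{\mu'}\,b_{x-}^{p-\mu}.\label{defA}
\end{align}

\begin{lemma}\label{lem:rep}
We have $\la A^*B\ra=\la\hat A,\hat B\ra$. The vectors $\hat A$ are exactly the finitely supported vectors with finitely many particles. If $\Lambda$ contains all sites within distance $2$ of those occurring in $A$, then
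\[
\partial_t\alpha_t(A)=\ii\alpha_t(A_1),\qquad\text{where }\hat A_1=\cL\hat A .
\]
\end{lemma}

\begin{proof}
The representation has the correct commutation relations and two-point function, and both states obey Wick's rule. Wick ordering becomes normal ordering of the $b$'s. This proves the first two claims.

Let $\tau<\infty$. The fields $\tilde\phi_x=\vartheta b_{x-}+\vartheta^{-1}b^*_{x+}$ commute with $\phi$ and $\phi^*$. We have
\[
\mathbb H_\Lambda=\sigma\Big(\sum_{x,y}h(x-y)\phi_x^*\phi_y+\frac{\kappa g}p\sum_x{:}\phi_x^{*p}\phi_x^p{:}\Big),\qquad \sigma^{-1}=2\sinh(1/2\tau).
\]
Expanding $\mathbb H_\Lambda(\phi)-\mathbb H_\Lambda(\tilde\phi)$ gives the restriction of $\cL$ to $\Lambda$. This operator annihilates the vacuum, so it maps $\hat A$ to $[\mathbb H_\Lambda,A]|0\ra$.

For $\tau=\infty$, the derivatives $\partial/\partial\bar\phi_x$ and $\partial/\partial\phi_x$ act as $b_{x+}$ and $b_{x-}$. By \eqref{dnls}, the interaction contributes
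\[
\kappa g\sum_x\big({:}\phi_x^{*p}\phi_x^{p-1}{:}\,b_{x+}-{:}\phi_x^{*(p-1)}\phi_x^p{:}\,b_{x-}\big),
\]
which is $g\cA$. In both cases, differentiation under the expectation is allowed because the total mass is conserved and has finite moments.
\end{proof}

Write $\cA=\sum_{j=1}^\nu\cA_j$, where $\cA_j$ annihilates $j$ particles and creates $\nu+1-j$. Then $\cA_j^*=\cA_{\nu+1-j}$, and
\[
\cA_1=\kappa\sum_x\sum_{\varsigma=\pm}\varsigma\,b_{x\varsigma}^{*p}\,b_{x,-\varsigma}^{*(p-1)}\,b_{x\varsigma}
\]
does not depend on $\tau$. In each monomial of \eqref{defA}, the signs of the annihilated particles sum to $\mu+\mu'-p$, and so do those of the created ones. Since $[0]=0$, this sum is nonzero. In particular, \emph{a pair that is annihilated or created has equal signs}.

Given $j$ signs, define $R_j:\cF_n\to\ell^2(\Z^d)\otimes\cF_{n-j}$ by placing the first $j$ particles at a common site $y$:
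\[
(R_j\psi)(y;\cdot)=\psi\big((y,\varsigma_1),\dots,(y,\varsigma_j),\cdot\big).
\]
We suppress the signs in the notation. Then $\|R_j\|\le1$, and on $\cF_n$,
\begin{equation}\label{RR}
\cA_j\text{ is a sum of boundedly many terms }c\,R_{\nu+1-j}^*R_j\text{ with }|c|\lesssim n^p .
\end{equation}
The adjoint $R^*$ includes symmetrization. The bound on $c$ is uniform in $\tau\ge\tau_0$.

\subsection{The effective generator}
Let $U(t)=e^{-\ii t\cL_0}$. It acts on each particle by convolution with $G_t$ or $\overline{G_t}$. Let $\cH_*$ be either $\cF_1$ or the subspace of $\cF_2$ with one particle of each sign. We claim that
\begin{equation}\label{Mdecay}
\big\|\cA_\nu U(v)\cA_1\big\|_{\cH_*\to\cH_*}\lesssim\|G_v\|_\nu^\nu+\|G_v\|_\infty^{\nu-1}\lesssim\la v\ra^{-4/3}.
\end{equation}
The operator $\cA_\nu$ either absorbs all $\nu$ new particles, or absorbs $\nu-1$ of them together with the other initial particle. The first term is a convolution with a product of $\nu$ kernels. The second is a multiplication by a product of $\nu-1$ kernels, composed with bounded operators. Lemma~\ref{lem:disp} gives the last inequality in \eqref{Mdecay}.

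Therefore
\[
\cC_*=\int_0^\infty\cA_\nu U(v)\cA_1U(-v)\dd v
\]
is bounded on $\cH_*$. On $\cF_1$ we denote it by $\Sigma$. It is the Fourier multiplier \eqref{defS} for the sign $+$, and its complex conjugate for the sign $-$.

A \emph{bounded solution} is a function $\Psi:\R\to\cF$ with $\|\Psi(t)\|\le1$ whose components are $C^1$ and satisfy $\ii\partial_t\Psi_n=(\cL\Psi)_n$. The right-hand side involves only finitely many components, so no self-adjointness is needed. Both theorems will follow from the next statement.

\begin{proposition}\label{prop:main}
Let $0\le t\le T$, and let $\Psi$ be a bounded solution with $\Psi(t)\in\cH_*$. For every unit vector $\chi\in\cH_*$ and every $K>0$,
\[
\big|\la\Psi(0),\chi\ra-\la\Psi(t),e^{-\ii t\cL_0-g^2t\cC_*}\chi\ra\big|\le C_K\ell^{-K}.
\]
\end{proposition}

\section{From free to interacting smoothing estimates}\label{sec:smooth}

Let $1\le T'\le T$. We call an operator $B$ on $\cF_n$ \emph{$K$-smooth up to time $T'$} if $\|B\|\le1\le K$ and
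\[
\int_0^{T'}\|BU(t)\psi\|^2\dd t\le K^2\|\psi\|^2\qquad\text{for all }\psi\in\cF_n .
\]
By duality and Schur's test, any $K\geq1$ with $K^2\geq\int_{-T'}^{T'}\|BU(t)B^*\|\dd t$ is admissible.

For $B=R_j$ we may drop the symmetrization in this criterion. The integrand is then the norm of a convolution with a product of $j$ kernels, and is at most $\|G_t\|_j^j$. By Lemmas~\ref{lem:disp} and~\ref{lem:pair}, the operators $R_j$ occurring in \eqref{RR} are $K_j$-smooth, uniformly in $n$, with
\begin{equation}\label{Kj}
\begin{array}{lllll}
\text{(A)}&K_1=K_2=T'^{1/2},&K_3=CT'^{1/4},&K_4=\ell^C,&K_5=C;\\[2pt]
\text{(B)}&K_1=T'^{1/2},&K_2=CT'^{1/8},&K_3=C.&
\end{array}
\end{equation}
In both cases,
\begin{equation}\label{KK}
K_jK_{\nu+1-j}\le\ell^CT'^{1/2}.
\end{equation}

In case (A), let
\[
E=\{q\in\T^d:|\cos(q^1/2)|<g\},\qquad\text{so that}\quad |E|\lesssim g .
\]
Let $\one_E$ act as a Fourier multiplier in the common site $y$. By Lemma~\ref{lem:pair}, for equal signs,
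\begin{equation}\label{Kgood}
\one_{E^c}R_2\text{ is }Cg^{-3/4}\text{-smooth up to time }T .
\end{equation}

\begin{proposition}\label{prop:smooth}
Let $\Psi$ be a bounded solution and let $n\le\ell$. If $B$ is $K$-smooth on $\cF_n$ up to time $T$, then
\[
\|B\Psi_n\|_{L^2(0,T)}\le\ell^CK .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: A retarded estimate.}
Let $I=[t_0,t_0+T']$. Suppose that $B$ and $B'$ are $K$-smooth and $K'$-smooth up to time $T'$. Then
\begin{equation}\label{ret}
\Big\|B\int_{t_0}^tU(t-t')B'^*F(t')\dd t'\Big\|_{L^2(I)}\le C\ell\,KK'\,\|F\|_{L^2(I)} .
\end{equation}
This is the Rademacher--Menshov argument. Decompose the triangle $\{t'<t\}\subset I^2$ into dyadic squares of $O(\ell)$ sizes, and diagonal triangles of side at most $1$. Each square defines an operator of norm at most $KK'$. Squares of the same size have disjoint projections on both axes, so their sum obeys the same bound. The diagonal triangles together have norm at most $1$.

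\textbf{Step 2: Iteration over the sectors.}
Take $T'=g^{-2}\ell^{-2A}$, with $A$ a large constant, and use the constants \eqref{Kj} for this $T'$. Set
\[
X_n=\max_{n'\le n}\ \max_{R_j}\ K_j^{-1}\|R_j\Psi_{n'}\|_{L^2(I)} .
\]
The inner maximum runs over the operators occurring in \eqref{RR}. We apply $B$ to Duhamel's formula for $\Psi_n$ on $I$, and use \eqref{RR}, \eqref{ret} and \eqref{KK}. For $n\le\ell^2$ this gives
\begin{equation}\label{iter}
\|B\Psi_n\|_{L^2(I)}\le K\big(1+\ell^CgT'^{1/2}X_{n+\nu}\big)\le K\big(1+\tfrac12X_{n+\nu}\big),
\end{equation}
once $A>C$.

Choosing $B=R_j$ yields $X_n\le1+\frac12X_{n+\nu}$ for $n\le\ell^2$. On the other hand, $X_n\le T'^{1/2}\le g^{-1}$ for every $n$. After $\lceil2\ell\rceil$ iterations we obtain $X_n\le3$ for $n\le2\ell$. Hence \eqref{iter} gives $\|B\Psi_n\|_{L^2(I)}\le3K$ for $n\le\ell$. Finally, $[0,T]$ is covered by $O(\ell^{2A})$ such intervals.
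\end{proof}

\section{From the hierarchy to a branching evolution}\label{sec:branch}

\subsection{The approximate solution}
Set
\[
N=\lceil\ell^{1/4}\rceil,\qquad L=e^N .
\]
We write $X\lessapprox Y$ if $X\le e^{CN^2}Y$. Note that $e^{CN^2}=g^{-o(1)}$. In the inductions below, the passage from one generation to the next costs a factor $e^{CN}$, with $C$ independent of the generation. Thus $N$ such steps are compatible with this notation.

Let $\Sigma_L$ be defined like $\Sigma$, with the $v$-integral restricted to $[0,L]$. By \eqref{Mdecay} and \eqref{defS},
\begin{equation}\label{SL}
\|\Sigma_L\|\lesssim1,\qquad\|\Sigma-\Sigma_L\|\lesssim L^{-1/3},\qquad\|\partial_k^\gamma\Sigma_L\|_\infty\lesssim_\gamma L^{1+|\gamma|}.
\end{equation}
Let $\mathrm d\Gamma$ denote second quantization, and put
\[
W(t)=\exp\big(-\ii t\cL_0-g^2t\,\mathrm d\Gamma(\Sigma_L)\big).
\]
This operator acts on each particle separately, by a convolution $w_t$ that depends on the sign.

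Let $|t|,|t'|\le T$. By \eqref{SL} and Sobolev embedding, the multiplier $e^{-g^2t\Sigma_L}$ has a kernel of $\ell^1$-norm at most $L^C$. Hence the kernels of $w_t$ and $w_t^*w_{t'}$ satisfy
\begin{equation}\label{wker}
\|w_t\|_r\le L^C\|G_t\|_r,\qquad\|w_t^*w_{t'}\|_r\le L^C\|G_{t'-t}\|_r .
\end{equation}
Moreover, $\|W(t)\|\le e^{Cn}$ on $\cF_n$.

Given a unit vector $\chi\in\cH_*$, define the \emph{generations}
\begin{equation}\label{gen}
\psi^0(t)=e^{-\ii t\cL_0-g^2t\cC_*}\chi,\qquad
\psi^{i+1}(t)=-\ii g\int_0^tW(v)\cA_1\psi^i(t-v)\dd v,\quad 0\le i<N .
\end{equation}
Generation $i$ has at most $2+(\nu-1)i$ particles. Put $\cC^0=\cC_*$, $\cC^i=\mathrm d\Gamma(\Sigma_L)$ for $i\ge1$, and $\psi^{-1}=0$. Then
\begin{equation}\label{geneq}
\ii\partial_t\psi^i=(\cL_0-\ii g^2\cC^i)\psi^i+g\cA_1\psi^{i-1}.
\end{equation}

\subsection{Estimates on encounters}
A \emph{probe} of order $j$ and delay $u$ at time $t$ is an operator $\Pi$ of the following form. On each of the first $j$ particles it applies a translation and an operator $w_{u_a}$, where $u\le u_a\le T-t$. It then applies $R_j$. Thus $\|\Pi\psi\|^2$ measures the probability of a future encounter of $j$ particles. A probe of order $j\geq2$ factors through a probe of order two.

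In \eqref{gen}, the operator $\cA_1$ replaces a \emph{parent} at a site $x$ by $\nu$ \emph{children}. We call the remaining particles \emph{spectators}. Expanding the symmetrization, we write $\Pi\psi^{i+1}(t)$ as a linear combination, with coefficients of total size $O(N^p)$, of vectors
\begin{equation}\label{Y}
Y(y,z)=g\int_0^t\mathrm dv\sum_xQ_v(y-x)\prod_{b=1}^{\nu-m}w_v(z_b-x)\,F_v(x,y).
\end{equation}
The notation is as follows.
\begin{itemize}
\item The probe acts on $m$ children and on $j-m$ spectators. The $z_b$ are the positions of the other children.
\item $Q_v$ is the product of the translated kernels $w_{u_a+v}$ of the $m$ probed children. If $m=0$, then $Q_v\equiv1$.
\item $F_v(x,y)$ is $\psi^i(t-v)$ with the parent at $x$, after the spectators have been evolved and the probed ones placed at $y$. It takes values in the Hilbert space of the unprobed spectators.
\end{itemize}
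If $m=j$, then $F_v$ does not depend on $y$. We include the case $j=m=0$, where there is no probe and no variable $y$.

Up to a factor $e^{CN}$, the $\ell^2$-norm $\|F_v\|$ is bounded by $\|\psi^i(t-v)\|$. It is also bounded by the norm of a probe of order $j-m$ and delay $u+v$, applied to $\psi^i(t-v)$. For dyadic $V\geq1$, let $Y^V$ be the part of \eqref{Y} with $V\le\la v\ra<2V$.

\begin{lemma}\label{lem:step}
In the cases listed below,
\[
\|Y^V\|\le e^{CN}g\,V^e\sup_{V\le\la v\ra<2V}\|F_v\| .
\]
\begin{center}
\begin{tabular}{cccccc}
\toprule
case&$m$&$j-m$&$(q,r)$&$(\alpha,\beta)$&$e$\\
\midrule
\textup{A, B}&$0$&any&$(1,\infty)$&$(4/3,0)$&$1/2$\\
\textup{A}&$1$&$\ge1$&$(1,\infty)$&$(1,1/3)$&$1/6$\\
\textup{A}&$2$&$\ge1$&$(\infty,2)$&$(1,1/2)$&$0$\\
\textup{A}&$3$&$\ge1$&$(\infty,2)$&$(2/3,5/6)$&$-1/6$\\
\textup{A}&$2$&$0$&$(1,2)$&$(1/2,1/2)$&$1/4$\\
\textup{A}&$3$&$0$&$(2,4/3)$&$(1/2,3/4)$&$0$\\
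\textup{A}&$4$&$0$&$(\infty,1)$&$(1/3,1)$&$-1/6$\\
\textup{B}&$1$&$\ge1$&$(1,\infty)$&$(0,1)$&$0$\\
\textup{B}&$2$&$0$&$(3,6/5)$&$(1/2,1/2)$&$1/4$\\
\bottomrule
\end{tabular}
\end{center}
The two middle pairs of exponents are used in the proof. Moreover, if $j=\nu$, then
\begin{align}
\|Y\|&\le e^{CN}g\la u\ra^{-1/3}\sup_v\|F_v\|&&\text{for }m=\nu,\label{Yall}\\
\|Y\|&\le e^{CN}g\la u\ra^{-1/6}\sup_{v,\,x_0}\Big(\sum_x\|F_v(x,x+x_0)\|^2\Big)^{1/2}&&\text{for }m=\nu-1.\label{Yone}
\end{align}
\end{lemma}

\begin{proof}
Expand $\|Y^V\|^2$ as a double integral over $v$ and $v'$. The sum over $z$ produces a kernel $H_{v,v'}(x-x')$, which is a product of $\nu-m$ kernels of $w_v^*w_{v'}$. We claim that the integrand is at most
\begin{equation}\label{young}
g^2\|H_{v,v'}\|_q\,\|Q_v\|_r\|Q_{v'}\|_r\,\|F_v\|\,\|F_{v'}\|,
\end{equation}
where $1/q+2/r=1$ if $m<j$ or $m=0$, and $1/q+2/r=2$ if $m=j\geq1$.

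In the first situation, fix $y$ and apply Young's inequality in $x,x'$. With $1/\tilde r=1/2+1/r$, H\"older's inequality gives
\[
\|Q_v(y-\cdot)F_v(\cdot,y)\|_{\tilde r}\le\|Q_v\|_r\|F_v(\cdot,y)\|_2 .
\]
Then apply Cauchy--Schwarz in $y$. In the second situation, the sum over $y$ produces the convolution of $Q_{v'}$ with the reflected conjugate of $Q_v$. The product of this convolution with $H_{v,v'}$ has $\ell^1$-norm at most $\|H_{v,v'}\|_q\|Q_v\|_r\|Q_{v'}\|_r$. This proves \eqref{young}.

For the listed pairs $(q,r)$, H\"older's inequality, \eqref{wker} and Lemma~\ref{lem:disp} give
\[
\|H_{v,v'}\|_q\le e^{CN}\la v-v'\ra^{-\alpha},\qquad\|Q_v\|_r\le e^{CN}\la u+v\ra^{-\beta}.
\]
Integration gives the first claim, with $e=1-\frac12\min(\alpha,1)-\beta$.

For the last two bounds we estimate the integrand of \eqref{Y} at fixed $v$. If $m=\nu$, it is a convolution with $Q_v$, and $\|Q_v\|_1\le e^{CN}\la u+v\ra^{-4/3}$. If $m=\nu-1$, its squared norm is at most
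\[
C\sum_{x,y}|Q_v(y-x)|^2\|F_v(x,y)\|^2\le C\|Q_v\|_2^2\,\sup_{x_0}\sum_x\|F_v(x,x+x_0)\|^2 ,
\]
and $\|Q_v\|_2\le e^{CN}\la u+v\ra^{-7/6}$. Integrating in $v$ gives \eqref{Yall} and \eqref{Yone}.
\end{proof}

\begin{lemma}\label{lem:probe}
For $t\le T$ we have $\|\psi^i(t)\|\lessapprox1$. For $1\le i\le N$, the following bounds hold uniformly over probes $\Pi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\Pi$ has order at least two, then $\|\Pi\psi^i(t)\|\lessapprox g^{1/2}$.
\item If $\Pi$ has order $\nu$ and delay $u$, then
\[
\|\Pi\psi^i(t)\|\lessapprox g\la u\ra^{-1/6}+g^{7/6}.
\]
Each term $Y$ in its expansion is $\lessapprox g^{7/6}$, unless $m=\nu$, or $m=\nu-1$ and $i=1$.
\item In case \textup{(A)}, $\|\Pi\psi^i(t)\|\lessapprox g$ if $\Pi$ has order at least three, and $\|\one_E\Pi\psi^i(t)\|\lessapprox g^{15/14}$ if $\Pi$ has order four.
\end{enumerate}
\end{lemma}

\begin{proof}
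We argue by induction on $i$, summing Lemma~\ref{lem:step} over the $O(\ell)$ dyadic values $V\lesssim g^{-2}$. Since $gT^{1/2}\lesssim1$, the first row of the table gives the bound on $\|\psi^i\|$.

Generation $0$ has at most two particles. Hence, whenever two or more spectators are probed, the parent belongs to a generation $i-1\ge1$, and the induction hypothesis applies. In particular, for the bounds in (a) and (c), the terms with $m=0$ inherit the bound from the previous generation.

\textbf{Step 1: Proof of (a).}
It suffices to treat $j=2$. The terms with $m=2$ are $\lessapprox gT^{1/4}\lesssim g^{1/2}$. Those with $m=1$ are $\lessapprox gT^{1/6}\lesssim g^{2/3}$.

\textbf{Step 2: Proof of (b).}
For $m=\nu$, use \eqref{Yall}. For $m=\nu-1$, use \eqref{Yone}. The last factor in \eqref{Yone} is bounded by a probe of order two acting on the parent and a spectator. So these terms are $\lessapprox g\la u\ra^{-1/6}$ if $i=1$, and $\lessapprox g^{3/2}$ if $i\ge2$.

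For $1\le m\le\nu-2$, at least two spectators are probed. The table and (a) give $gT^{1/6}g^{1/2}\lesssim g^{7/6}$.

For $m=0$, the probe in $F_v$ has delay at least $v$. By induction,
\[
\|Y^V\|\lessapprox gV^{1/2}\big(gV^{-1/6}+g^{7/6}\big)\lesssim g^{7/6}.
\]

\textbf{Step 3: Proof of (c).}
Let $j=3$. The terms with $m=2$ or $3$ are $\lessapprox g$. Those with $m=1$ are $\lessapprox g^{7/6}$, as in Step 2.

Let $j=4$. The terms with $m=1$ or $2$ are $\lessapprox g^{7/6}$, even without $\one_E$. For $m=3$ or $4$, the part of \eqref{Y} with $v>V_0$ is $\lessapprox gV_0^{-1/6}$.

For $v\le V_0$ we pass to momentum variables. Let $q$ be the momentum conjugate to $y$, and let $k_b$ be the momenta of the unprobed children. There is at least one such child. The integrand is an integral of bounded multipliers against the input, at total momentum $P=q+\sum_bk_b$ of the parent and, if $m=3$, the probed spectator. Hence it is bounded pointwise by $C\theta(P)$, where $\theta(P)$ is the norm of the input at total momentum $P$. Integrating $\theta^2$ over the $k_b$ and over $q\in E$ gives $|E|\,\|\theta\|_2^2\lessapprox g$. Thus this part is $\lessapprox gV_0g^{1/2}$. Choose $V_0=g^{-3/7}$.
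\end{proof}

\subsection{Merging reproduces the damping}
For $0\le i<N$, set
\[
r^i=g\cA_\nu\psi^{i+1}+\ii g^2\cC^i\psi^i .
\]

\begin{lemma}\label{lem:res}
There is a function $\varrho\geq0$ with $\int_0^T\varrho\dd t\lessapprox g^{1/9}$ such that, for $t\le T$,
\[
\|r^i(t)\|\le\varrho(t)+Cg^2NL^{-1/3}\|\psi^i(t)\| .
\]
\end{lemma}

\begin{proof}
Let $V_0=g^{-1/3}$. By \eqref{RR} and Lemma~\ref{lem:probe}(b), $\|r^i(t)\|\lessapprox g^2$. This suffices for $t\le V_0$, so let $t>V_0$.

Define
\[
M(v)=\cA_\nu W(v)\cA_1W(-v)\big|_{\cH_*}\quad(i=0),\qquad
M(v)=\mathrm d\Gamma\Big(\cA_\nu W(v)\cA_1W(-v)\big|_{\cF_1}\Big)\quad(i\ge1).
\]
Let $M_0(v)$ be the same operator with $U$ in place of $W$. For $i\geq1$, the operator $M(v)$ collects exactly the terms in which $\cA_\nu$ absorbs all $\nu$ children. By Lemma~\ref{lem:probe}(b), the other terms are negligible. Thus, for every $i$,
\[
\Big\|g\cA_\nu\psi^{i+1}(t)+\ii g^2\int_0^tM(v)W(v)\psi^i(t-v)\dd v\Big\|\lessapprox g^{2+1/6}.
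\]

The proof of \eqref{Mdecay}, together with \eqref{wker}, gives $\|M(v)\|+\|M_0(v)\|\lessapprox\la v\ra^{-4/3}$. From the definition of $W$ and from \eqref{geneq},
\[
\|M(v)-M_0(v)\|\lessapprox g^2v,\qquad\|W(v)\psi^i(t-v)-\psi^i(t)\|\lessapprox gv .
\]
We use these two bounds for $v\le V_0$, and the decay for $v>V_0$. This gives
\[
\Big\|\int_0^tM(v)W(v)\psi^i(t-v)\dd v-\int_0^\infty M_0(v)\dd v\;\psi^i(t)\Big\|\lessapprox gV_0^2+V_0^{-1/3}\lesssim g^{1/9}.
\]
Finally, $\int_0^\infty M_0(v)\dd v$ equals $\cC_*$ for $i=0$ and $\mathrm d\Gamma(\Sigma)$ for $i\geq1$. By \eqref{SL}, the latter differs from $\cC^i$ by $O(NL^{-1/3})$.
\end{proof}

\subsection{Absence of explosion}

\begin{lemma}\label{lem:birth}
For every $K\geq1$ and all sufficiently small $g$,
\[
\sup_{t\le T}\ \sum_{i=0}^N(i+1)^K\|\psi^i(t)\|^2\le C_K .
\]
\end{lemma}

\begin{proof}
Let $J^i=2g^2\operatorname{Re}\la\psi^i,\cC^i\psi^i\ra$. Since $\cC^i$ is a one-body operator for $i\geq1$, and $\operatorname{Re}\Sigma\ge0$, we have
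\[
|J^i|\lesssim g^2(i+1)\|\psi^i\|^2,\qquad J^N\ge-Cg^2NL^{-1/3}\|\psi^N\|^2 .
\]
By \eqref{geneq} and $\cA_1^*=\cA_\nu$,
\[
\partial_t\|\psi^i\|^2=-J^i+2\operatorname{Im}\la g\cA_\nu\psi^i,\psi^{i-1}\ra
=J^{i-1}-J^i+2\operatorname{Im}\la r^{i-1},\psi^{i-1}\ra ,
\]
where $J^{-1}=0$ and $r^{-1}=0$.

Let $S(t)$ be the sum in the statement. We sum by parts and use
\[
(i+1)\big((i+2)^K-(i+1)^K\big)\le C_K(i+1)^K .
\]
Lemma~\ref{lem:res}, together with $NL^{-1/3}\lesssim1$ and $\|\psi^i\|\lessapprox1$, then gives
\[
S'(t)\le C_Kg^2S(t)+C_KN^{K+1}e^{CN^2}\varrho(t).
\]
The integral of the last term tends to zero as $g\to0$. Since $S(0)=1$, Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{Conclusion of the main results}\label{sec:end}

\subsection{Comparison of the two evolutions}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\tilde\psi=\sum_{i=0}^N\psi^i$. By \eqref{geneq} and $\cA_\nu\psi^0=0$,
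\[
\cL\tilde\psi-\ii\partial_t\tilde\psi=\sum_{i<N}r^i+\big(\ii g^2\cC^N+g\cA_1\big)\psi^N+g\sum_{1<j<\nu}\cA_j\tilde\psi=:\mathcal E .
\]
Since $\cL$ is symmetric, $\partial_t\la\Psi,\tilde\psi\ra=\ii\la\Psi,\mathcal E\ra$. Also $\tilde\psi(0)=\chi$ and $\la\Psi(t),\tilde\psi(t)\ra=\la\Psi(t),\psi^0(t)\ra$. It therefore suffices to bound $\int_0^T|\la\Psi,\mathcal E\ra|$. Only sectors with $O(N)\le\ell$ particles occur, so Proposition~\ref{prop:smooth} applies to each of them.

\textbf{Step 1: The merging errors.}
By Lemmas~\ref{lem:res} and~\ref{lem:birth}, the terms $r^i$ contribute at most $g^{1/10}+CN^2L^{-1/3}$.

\textbf{Step 2: The last generation.}
By \eqref{RR}, and Proposition~\ref{prop:smooth} with $B=R_\nu$, the terms containing $\psi^N$ contribute at most
\[
\big(CN+\ell^CgT^{1/2}\big)\sup_t\|\psi^N(t)\|\le C_{K'}\ell^CN^{-K'/2}.
\]
Here $K'$ is arbitrary, by Lemma~\ref{lem:birth}, and the exponent $C$ does not depend on $K'$.

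\textbf{Step 3: The intermediate vertices.}
Let $1<j<\nu$. Then $\cA_j\psi^0=0$, because an annihilated pair must have equal signs. For $i\ge1$, \eqref{RR} and Proposition~\ref{prop:smooth} give
\[
g\int_0^T|\la\Psi,\cA_j\psi^i\ra|\lessapprox K_{\nu+1-j}\,\sup_t\|R_j\psi^i(t)\| ,
\]
with $T'=T$ in \eqref{Kj} and a maximum over the signs. We now use Lemma~\ref{lem:probe}.

In case (B), $j=2$ and the right-hand side is $\lessapprox g^{-1/4}g^{1/2}$. In case (A), it is $\lessapprox g^{1/2}$ for $j=2$, and $\lessapprox g^{-1/2}g$ for $j=3$. For $j=4$ we write
\[
R_2^*R_4=(\one_{E^c}R_2)^*R_4+R_2^*\,\one_ER_4 .
\]
By \eqref{Kgood}, the first part contributes $\lessapprox g^{-3/4}g$. The second contributes $\lessapprox g^{-1}g^{15/14}$.

Since $N\geq\ell^{1/4}$ and $L=e^N$, all these errors are $O(\ell^{-K})$ when $K'$ is large enough.
\end{proof}

\subsection{The thermodynamic limit and the field correlation}
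Let $A_\Lambda,A'_\Lambda$ be polynomials in the fields on $\Lambda$. Suppose that $\hat A_\Lambda,\hat A'_\Lambda$ lie in $\cH_*$, have norm at most $1$, and converge to $\chi,\chi'$. We claim that, for $t\le T$,
\begin{equation}\label{key}
\limsup_{\Lambda\uparrow\Z^d}\big|\la\alpha_t(A'_\Lambda)^*A_\Lambda\ra-\la\chi',e^{-\ii t\cL_0-g^2t\cC_*}\chi\ra\big|\le C_K\ell^{-K}.
\end{equation}

By invariance of the state and Lemma~\ref{lem:rep}, there is a vector $\Psi^\Lambda(t')$, supported in $\Lambda$ and of norm at most $1$, such that
\[
\la\hat B,\Psi^\Lambda(t')\ra=\la\alpha_{t'-t}(B)^*A'_\Lambda\ra
\]
for all polynomials $B$ on $\Lambda$. For fixed $B$ and large $\Lambda$, the derivative of the left-hand side is $-\ii\la\cL\hat B,\Psi^\Lambda(t')\ra$.

By Arzel\`a--Ascoli, any sequence of boxes has a subsequence along which $\Psi^\Lambda(t')$ converges weakly, locally uniformly in $t'$. The limit $\Psi$ satisfies the hierarchy in weak integral form. Since $\cL$ is bounded on each sector, the components of $\Psi$ are Lipschitz, and hence $C^1$. Thus $\Psi$ is a bounded solution with $\Psi(t)=\chi'$. Moreover,
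\[
\la\alpha_t(A'_\Lambda)^*A_\Lambda\ra=\la\Psi^\Lambda(0),\hat A_\Lambda\ra\longrightarrow\la\Psi(0),\chi\ra .
\]
Proposition~\ref{prop:main} now gives \eqref{key}.

\begin{proof}[Proof of Theorem~\ref{thm:F}]
We have $\phi^*(f)|0\ra=\vartheta\sum_{x\in\Lambda}f(x)b^*_{x+}|0\ra$ and $\vartheta^2=e^{1/(2\tau)}$. Apply \eqref{key} with $\cH_*=\cF_1$, where $\cC_*=\Sigma$.
\end{proof}

\subsection{Identification of the collision operator}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have
\[
\Xi(f)|0\ra=\sum_{x,y\in\Lambda}J_f(x,y)\,b^*_{x+}b^*_{y-}|0\ra .
\]
We identify the two-particle space $\cH_*$ with $\ell^2(\Z^d\times\Z^d)$. By Parseval's identity and convergence of Riemann sums, $\|J_f\|\to\|f\|_{L^2}$. In view of \eqref{key}, it remains to prove that
\begin{equation}\label{last}
\big\la J_{f'},e^{-\ii sg^{-2}\cL_0-s\cC_*}J_f\big\ra\longrightarrow\la f',f_s\ra
\end{equation}
uniformly in $s\le s_0$. This statement does not involve $\tau$. Both evolutions are uniformly bounded. By density, we may therefore assume that the Fourier transforms $\hat f(\xi,k)$ and $\hat f'(\xi,k)$ in the variable $r$ have compact support.

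The operators $\cL_0$ and $\cC_*$ commute with translations. They decompose over the total momentum $q$, and the fibre consists of the kernels
\[
\int\varphi(k)e^{\ii(k+q)\cdot x-\ii k\cdot y}\dd k,\qquad\varphi\in L^2(\T^d).
\]
On this fibre, $\cL_0$ is multiplication by $\omega_q(k)=\omega(k+q)-\omega(k)$.

The operator $\cA_1$ maps $\varphi$ to a state with $p$ particles of each sign, whose momenta satisfy $\sum k_j-\sum k_j'=q$. Its symmetrized coefficient is $-\frac\kappa pD_q\varphi$, where
\[
D_q\varphi=\sum_j\varphi(k_j-q)-\sum_j\varphi(k'_j).
\]
The squared norm of such a state carries a factor $p!^2$. Hence the fibre $\cC_*(q)$ is given by
\[
\la\varphi',\cC_*(q)\varphi\ra=(p-1)!^2\int_0^\infty\mathrm dv\int_{\sum k_j-\sum k_j'=q}e^{-\ii v\Omega}\,\overline{D_q\varphi'}\,D_q\big(e^{\ii v\omega_q}\varphi\big)\dd\mathbf k .
\]

For fixed $v$, the integrand defines a multiplication operator plus an integral operator, both with smooth dependence on $q$. By \eqref{Mdecay}, its norm is $O(\la v\ra^{-4/3})$ for almost every $q$, and hence for every $q$. Therefore $\cC_*(q)$ is norm continuous.

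At $q=0$, exchanging $k_j$ with $k_j'$ reverses the sign of $\Omega$ and preserves $\overline{D\varphi'}D\varphi$. So $\int_0^\infty\mathrm dv$ may be replaced by $\frac12\int_\R\mathrm dv$. This shows that $\cC_*(0)=\cC$, as defined in \eqref{defC}.

For small $g$, the component of $J_f$ at $q=g^2\xi$ is $g^{-d}\hat f(\xi,\cdot)$. Moreover,
\[
\ii g^{-2}\omega_{g^2\xi}+\cC_*(g^2\xi)\longrightarrow\ii\,\xi\cdot\nabla\omega+\cC
\]
in operator norm, uniformly for bounded $\xi$. The exponentials converge in the same sense, and Parseval's identity gives \eqref{last}.
\end{proof}

\appendix
\section{Dispersive estimates for the free lattice evolution}\label{app}

We use van der Corput's lemma \cite[Chapter~VIII, Proposition~2]{Ste93}. It states that
\[
\Big|\int_Ie^{\ii t\Phi}\Big|\le C_j(\lambda|t|)^{-1/j}\qquad\text{if }|\Phi^{(j)}|\ge\lambda\text{ on the interval }I,
\]
where for $j=1$ one also assumes that $\Phi'$ is monotone.

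\begin{lemma}\label{lem:disp}
Under Assumption~\ref{ass}, for $2\le r\le\infty$,
\[
\|G_t\|_r\lesssim_r\la t\ra^{-d\gamma(r)},\qquad\gamma(r)=\min\Big\{\frac12-\frac1r,\ \frac13\Big(1-\frac1r\Big)\Big\},
\]
with an additional factor $\log^d(2+|t|)$ when $r=4$.
\end{lemma}

\begin{proof}
The kernel is a tensor product, so we may take $d=1$. The cases $r=2$ and $|t|\le1$ are immediate. With $c=\cos k$, we have
\[
\epsilon''=2(8\zeta c^2+c-4\zeta).
\]
This polynomial in $c$ has simple roots, and they differ from $\pm1$ because $\zeta\ne\pm\frac14$. Hence the zeros of $\epsilon''$ are simple.

Split $\T$ into the regions at dyadic distance $\delta\geq|t|^{-1/3}$ from these zeros, and an innermost region of size $\delta\sim|t|^{-1/3}$. The corresponding part of $G_t$ has $\ell^2$-norm $O(\delta^{1/2})$ and $\ell^\infty$-norm $O((|t|\delta)^{-1/2})$. Its $\ell^r$-norm is therefore
\[
O\big(|t|^{-(1/2-1/r)}\delta^{2/r-1/2}\big).
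\]
Summing over $\delta$ gives the result.
\end{proof}

\begin{lemma}\label{lem:pair}
The Fourier transform $\mathfrak m_t(q)$ of $G_t^2$ satisfies
\[
|\mathfrak m_t(q)|\lesssim\la t\cos(q^1/2)\ra^{-1/2}\quad\text{in case \textup{(A)}},\qquad
|\mathfrak m_t(q)|\lesssim\la t\ra^{-3/4}\quad\text{in case \textup{(B)}}.
\]
\end{lemma}

\begin{proof}
The function $\mathfrak m_t(q)$ is a product of $d$ integrals $\int e^{\ii t\Phi(k)}\dd k$, each bounded by $1$, with
\[
\Phi(k)=c_1\cos k+c_2\cos2k,\qquad c_1=4\cos(q^j/2),\quad c_2=4\zeta\cos q^j .
\]
If $\zeta=0$, the first factor is $O(\la tc_1\ra^{-1/2})$.

If $\zeta\neq0$, then $|c_1|+|c_2|$ is bounded below. The first four derivatives of $\Phi$ can vanish at one point only if $c_1=c_2=0$. By compactness, $\T$ splits into boundedly many intervals on each of which $\Phi'$ is monotone and one of these derivatives is bounded below. Each factor is thus $O(\la t\ra^{-1/4})$, and $d\ge3$.
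\end{proof}

\end{document}
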